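\documentclass[11pt,a4paper]{article}
\usepackage[margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}{Structural condition}[section]
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T^2}
\newcommand{\bD}{\mathbb D}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\bU}{\mathbb U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\dd}{\,\mathrm dx}
\newcommand{\dt}{\,\mathrm dt}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\curl}{\operatorname{curl}}
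\newcommand{\diver}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Global Smooth Solutions for the Two-Dimensional Heat-Conducting
Compressible Flow with Temperature-Dependent Shear Viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A unique global smooth solution of the two-dimensional compressible
Navier--Stokes--Fourier system for an ideal polytropic gas is constructed on
the torus for all smooth data with positive density and temperature. The heat
conductivity is constant, the shear viscosity grows like $\theta^\alpha$ for
any fixed $0<\alpha<1/2$, and the bulk viscosity grows like $\rho^\beta$ with
$\beta>6$. No symmetry is imposed, and the size of the data is unrelated to the
coefficients. The density is bounded by means of a weighted estimate for the
effective viscous flux. This estimate is obtained from elliptic theory on discs
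adapted to the temperature and from a joint energy inequality for the
acceleration and the heating rate.
\end{abstract}

\section{Introduction and main results}\label{sec:intro}

This paper concerns two-dimensional flows of a viscous, heat-conducting ideal
gas whose shear viscosity depends on the temperature. We prove that smooth
solutions exist for all time, whatever the size of the initial data.

On $\TT=\R^2/\mathbb Z^2$, the density $\rho$, the velocity $u$, and the
temperature $\theta$ satisfy
\begin{equation}\label{eq:system}
\begin{cases}
 \rho_t+\diver(\rho u)=0,\\
 \rho\dot u=\diver\bT,\\
 c_v\rho\dot\theta-\kappa\Delta\theta=Q-P\diver u,
\end{cases}
\qquad (\rho,u,\theta)|_{t=0}=(\rho_0,u_0,\theta_0).
\end{equation}
Here $c_v,\kappa>0$ are constants, and a dot denotes the material derivative
$D_t=\partial_t+u\cdot\nabla$. We write
\[
 L_{ij}=\partial_ju_i,\qquad \bD=\tfrac12(L+L^{\mathsf T}),\qquad d=\diver u,
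 \qquad \omega=\curl u=\partial_1u_2-\partial_2u_1,
\]
and $\nabla^\perp=(-\partial_2,\partial_1)$. With the gas constant normalized
to one, the constitutive relations are
\[
 P=\rho\theta,\qquad \bS=2\mu(\theta)\bD+\lambda(\rho)dI,\qquad
 \bT=\bS-PI,\qquad Q=\bS:\bD .
\]

\begin{assumption}[Viscosities]\label{ass}
The coefficients $\mu>0$ and $\lambda\ge0$ belong to $C^\infty((0,\infty))$.
There are $\alpha,\alpha_1\in(0,1/2)$, $\beta>6$, and $C_0\ge1$ such that
\begin{align}
 \theta|\mu'(\theta)|&\le\alpha_1\mu(\theta)\quad(\theta>0),&
 C_0^{-1}\theta^\alpha&\le\mu(\theta)\le C_0\theta^\alpha\quad(\theta\ge1),
 \label{eq:mu}\\
 \rho|\lambda'(\rho)|&\le C_0(1+\lambda(\rho)),&
 C_0^{-1}&\le\frac{1+\lambda(\rho)}{1+\rho^\beta}\le C_0\quad(\rho>0).
 \label{eq:lambda}
\end{align}
\end{assumption}
The model case is $\mu=\mu_0\theta^\alpha$ and $\lambda=\rho^\beta$.

For barotropic flow with constant $\mu$ and $\lambda=\rho^\beta$, large
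two-dimensional strong solutions go back to Vaigant and
Kazhikhov~\cite{VK}, who assumed $\beta>3$. Vacuum was admitted by Jiu, Wang,
and Xin~\cite{JWX}. The exponent was lowered to $\beta>4/3$ by Huang and
Li~\cite{HL}, to $\beta>1$ by Fan, Jiang, Li, and L\"u~\cite{FJLL}, and to
$\beta=1$ by Li, Liang, and Ye~\cite{LLY} and Fan, Huang, and Lei~\cite{FHL}.
Fan and Huang~\cite{FH} added a transported entropy. The heat-conducting system
was treated by Lei and Song~\cite{LS1,LS2}, for constant shear viscosity and a
conductivity proportional to a positive power of the temperature.

Kinetic theory predicts a viscosity that increases with the
temperature~\cite{CC}. For such viscosities, large smooth solutions have been
difficult to obtain even in one dimension, where constant coefficients were
treated by Kazhikhov and Shelukhin~\cite{KS}. Liu, Yang, Zhao, and
Zou~\cite{LYZZ} require the adiabatic exponent to be close to one. Wang and
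Zhao~\cite{WZ} and Wang and Zhang~\cite{WZh} require the exponent of $\theta$
in the viscosity to be small in terms of the data, as do Wan and
Wang~\cite{WW} for symmetric flows. Li, Lu, and Shang~\cite{LLS1,LLS2} obtain
large solutions in one and three dimensions when the background temperature is
sufficiently high. For general large data in several dimensions, weak solutions
exist for pressure laws with elastic and radiative parts; see Feireisl and
Novotn\'y~\cite{FN}.

Our density bound follows the scheme of \cite{FJLL}. The effective viscous flux
is estimated with a weight, so that the energy dissipation controls its time
integral. Higher norms may depend on the maximal density through an arbitrary
power, because they enter this estimate only with an arbitrarily small
interpolation exponent. The viscosity primitive is then integrated along
trajectories.

Two further arguments are needed when $\mu$ depends on $\theta$. First, the
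flux no longer solves a Poisson equation with the acceleration as its only
source. We use that $\sqrt\theta$ is superharmonic up to a controlled error. In
two dimensions this gives discs on which $\nabla\log\mu$ is small in $L^2$, and
the flux estimates can be recovered there. Second, $\dot\mu$ couples the
acceleration to the heating rate at leading order. A suitable sum of the two
differentiated energy identities is coercive when $\alpha_1<1/2$.

Put $\nu=2\mu+\lambda$. The effective viscous flux and the heating rate are
\[
 G=\nu d-P,\qquad w=\dot\theta/\theta .
\]
We use the two energies
\begin{equation}\label{eq:energies}
 h(t)=1+\int\Bigl(Q+\frac{|\nabla\theta|^2}\theta\Bigr)\dd,\qquad
 Y(t)=\int\rho\Bigl(\frac12|\dot u|^2+\frac{c_v}8\theta w^2\Bigr)\dd .
\end{equation}

\begin{theorem}[Global smooth solutions]\label{thm:main}
Let the structural condition~\ref{ass} hold, and let
$\rho_0,u_0,\theta_0\in C^\infty(\TT)$ with $\rho_0>0$ and $\theta_0>0$. Then
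\eqref{eq:system} has a unique solution
$(\rho,u,\theta)\in C^\infty(\TT\times[0,\infty))$ with $\rho>0$ and
$\theta>0$. For every $T>0$,
\begin{equation}\label{eq:main}
 \sup_{0\le t\le T}\bigl(\|\rho\|_{L^\infty}+\|\theta^{-1}\|_{L^\infty}
   +\|\theta\|_{H^2}+\|u\|_{W^{1,4}}+Y\bigr)
 +\int_0^T\|G\|_{W^{1,4}}^2\dt\le C .
\end{equation}
The constant depends only on $T$, the coefficients, and an upper bound for
\begin{equation}\label{eq:data}
 \|\rho_0\|_{L^\infty}+\Bigl(\int\rho_0\dd\Bigr)^{-1}
 +\|\theta_0^{-1}\|_{L^\infty}+\|u_0\|_{H^1}+\|\theta_0\|_{H^2}+Y(0).
\end{equation}
\end{theorem}

\begin{remark}[Comparison with earlier results]
In \cite{LS1,LS2} the shear viscosity is constant, and a constant conductivity
is excluded. Theorem~\ref{thm:main} allows a temperature-dependent shear
viscosity and a constant conductivity, at the price of a larger $\beta$ and of
positive smooth data. In contrast to \cite{LYZZ,WZ,WZh,WW,LLS1,LLS2}, one fixed
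system is solved for all data. We know of no earlier result of this kind for an
ideal gas with temperature-dependent shear viscosity in more than one
dimension.
\end{remark}

\begin{remark}[Coefficient examples and scope]
For $0<\alpha<1/2$ and $\mu_0,\mu_1>0$, the laws $\mu_0\theta^\alpha$,
$\mu_0(1+\theta)^\alpha$, and $\mu_0+\mu_1\theta^\alpha$ satisfy \eqref{eq:mu}.
Neither endpoint is covered. The growth $\alpha>0$ is used for the dissipation
bound in Lemma~\ref{lem:basic} and in Lemma~\ref{lem:weighted}. At the
hard-sphere value $\alpha=1/2$, the quadratic form \eqref{eq:form} degenerates.
We do not claim that $\beta>6$ is optimal, and our bounds depend on $T$.
\end{remark}

Section~\ref{sec:apriori} proves the a priori bounds, and
Section~\ref{sec:global} deduces Theorem~\ref{thm:main}. In
Section~\ref{sec:apriori}, the letters $c,C$ denote positive constants with the
dependence stated in the theorem. Subscripts indicate further parameters.

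\section{Density and temperature estimates}\label{sec:apriori}

Fix $0<S\le T$ and a solution on $[0,S]$ with $\rho,\theta>0$ and
$(\rho,u,\theta)\in C([0,S];H^6)$.

\begin{proposition}[A priori estimates]\label{prop:apriori}
The bound \eqref{eq:main} holds on $[0,S]$, with a constant independent of $S$.
Moreover,
\begin{equation}\label{eq:extra}
 \int_0^S\bigl(\|\mu\omega\|_{W^{1,4}}^2+\|\theta\|_{W^{2,4}}^2\bigr)\dt\le C .
\end{equation}
\end{proposition}
This is proved in Subsection~\ref{sec:density}. Throughout,
\[
 s=\sqrt\theta,\qquad g=\frac G\mu,\qquad\Gamma=\frac Q\mu,\qquad
 \Pi=\frac{P^2}\nu,\qquad N=Q-Pd=\bT:\bD .
\]
Since $d^2\le2|\bD|^2$, we have
\begin{equation}\label{eq:Pd}
 2|\bD|^2\le\Gamma,\qquad\nu d^2\le2Q,\qquad P|d|\le\tfrac12Q+\Pi .
\end{equation}

\subsection{A density moment and the dissipation}

\begin{lemma}[Basic estimates]\label{lem:basic}
For $0<\eta<1$ and $1\le p<\infty$,
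\begin{gather}
 \theta\ge c,\qquad
 \int(\rho+\rho^\beta+\rho|u|^2+\rho\theta)\dd\le C,\label{eq:basic}\\
 \int_0^S\!\!\int\bigl(Q+\theta^{-1-\eta}|\nabla\theta|^2\bigr)\dd\dt\le C_\eta,
 \label{eq:dissipation}\\
 \|v\|_{L^p}\le C_p\Bigl(\|\nabla v\|_{L^2}+\int\rho|v|\dd\Bigr)
 \quad(v\in H^1),\label{eq:poincare}\\
 \|\theta\|_{L^p}\le C_ph,\qquad\int\Pi\dd\le Ch .\label{eq:thetap}
\end{gather}
\end{lemma}
\begin{proof}
The mass and the total energy $\int\rho(\frac12|u|^2+c_v\theta)\dd$ are
conserved. By \eqref{eq:Pd},
\begin{equation}\label{eq:super}
 c_v\rho\dot\theta-\kappa\Delta\theta\ge\tfrac12Q-\Pi .
\end{equation}
Where $\theta\le1$, \eqref{eq:mu} gives $\mu\ge\mu(1)\sqrt\theta$. Hence
$\nu\ge c\sqrt\theta(1+\lambda)\ge c\sqrt\theta\rho$ and
$\Pi\le C\rho\theta^{3/2}$ there. Evaluating \eqref{eq:super} at a spatial
minimum gives $(\min\theta)'\ge-C(\min\theta)^{3/2}$ for almost every time at
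which $\min\theta\le1$. Thus $\theta\ge c$, and consequently
\begin{equation}\label{eq:coefficients}
 \mu\asymp\theta^\alpha,\qquad\nu\asymp\theta^\alpha+\rho^\beta,\qquad
 |\mu'|\le C,\qquad\rho|\lambda'|\le C\nu .
\end{equation}
In particular $\nu\ge c\theta^{\alpha/2}\max\{1,\rho\}^2$. With
$\tilde\rho=\min\{1,\rho\}$, this gives
\begin{equation}\label{eq:Pi}
 \Pi\le C\tilde\rho\,\theta^{2-\alpha/2}.
\end{equation}

The entropy identity
\[
 \ddt\int\rho(c_v\log\theta-\log\rho)\dd
 =\int\Bigl(\frac Q\theta+\kappa\frac{|\nabla\theta|^2}{\theta^2}\Bigr)\dd\ge0
\]
and the energy bound give $\int\rho\log\rho\dd\le C$. Half of the mass
therefore lies in a set $\{\rho\le C\}$, so $\int\tilde\rho\dd\ge c$. For the
mean $\bar v$ of $v$, we have
$|\bar v|\int\tilde\rho\dd\le\int\rho|v|\dd+\|v-\bar v\|_{L^1}$. The
Sobolev--Poincar\'e inequality now proves \eqref{eq:poincare}. Taking
$v=\theta^{(1-\eta)/2}$ gives
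\begin{equation}\label{eq:thetaeta}
 \|\theta\|_{L^p}^{1-\eta}
 \le C_{p,\eta}\Bigl(1+\int\theta^{-1-\eta}|\nabla\theta|^2\dd\Bigr),
 \qquad0\le\eta<1 .
\end{equation}
Apply H\"older's inequality to \eqref{eq:Pi} with the finite measure
$\tilde\rho\theta\dd$. For a large fixed $p$,
\begin{equation}\label{eq:Pisub}
 \int\Pi\dd\le C\|\theta\|_{L^p}^{(1-\alpha/2)p/(p-1)}
 \le C\|\theta\|_{L^p}^{1-\alpha/3}.
\end{equation}
Together with the case $\eta=0$ of \eqref{eq:thetaeta}, this proves
\eqref{eq:thetap}.

Testing \eqref{eq:super} by $1$ and by $\theta^{-\eta}$ yields
\[
 \int_0^S\!\!\int\bigl(Q+\theta^{-1-\eta}|\nabla\theta|^2\bigr)\dd\dt
 \le C_\eta\Bigl(1+\int_0^S\!\!\int\Pi\dd\dt\Bigr).
\]
For $\eta=\alpha/4$, the right-hand side is sublinear in the left-hand side, by
\eqref{eq:thetaeta} and \eqref{eq:Pisub}. Hence $\iint\Pi\le C$, and
\eqref{eq:dissipation} follows for every $\eta$. Finally,
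\[
 \ddt\int\rho^\beta\dd=(1-\beta)\int\rho^\beta d\dd
 \le C\Bigl(\int\rho^\beta\dd\Bigr)^{1/2}\Bigl(\int Q\dd\Bigr)^{1/2},
\]
which gives the density moment in \eqref{eq:basic}.
\end{proof}

Define the provisional bounds
\[
 R=2+\sup_{t\le S}\|\rho\|_{L^\infty},\qquad k=R^\beta,\qquad
 M=R+\sup_{t\le S}\bigl(h+Y+\|\theta\|_{L^\infty}\bigr).
\]
We write $F_1\lesssim F_2$ if, for every $\varepsilon>0$, we have
$F_1\le C_\varepsilon M^\varepsilon F_2$ with $C_\varepsilon$ independent of
$t$, $S$, $R$, and $M$. For example, \eqref{eq:dissipation} gives
\begin{equation}\label{eq:inth}
 \int_0^Sh\dt\lesssim1 .
\end{equation}

\subsection{Elliptic estimates on adapted discs}\label{sec:elliptic}

In this subsection the time is fixed. Set
\[
 H=h+\|\theta\|_{L^\infty},\qquad W=RY+R^2H^{2-\alpha},\qquad
 f=c_v\rho s|w|+\frac\Pi s+\frac{\rho|\dot u|}{\sqrt\mu}+s .
\]
By \eqref{eq:Pi}, $\Pi^2/\theta\le CH^{2-\alpha}\rho\theta$. Therefore
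\begin{equation}\label{eq:f}
 \|f\|_{L^2}^2\le CW\le CM^4 .
\end{equation}
Inequality \eqref{eq:super} gives
\begin{equation}\label{eq:heat}
 -\kappa\Delta\theta\ge\tfrac12Q-sf,\qquad-\Delta s\ge-\frac f{2\kappa}.
\end{equation}
Using $\Delta u=\nabla d+\nabla^\perp\omega$, we write the momentum equation as
\begin{equation}\label{eq:flux}
 \nabla G+\mu\nabla^\perp\omega=\rho\dot u-2(\bD-dI)\nabla\mu .
\end{equation}
Division by $\mu$ gives
\begin{equation}\label{eq:fluxg}
 \nabla g+\nabla^\perp\omega
 =\frac{\rho\dot u}\mu-(gI+2\bD-2dI)\nabla\log\mu .
\end{equation}

Functions are extended periodically to $\R^2$. For a disc $B$, let
$\av v_{B,m}=(|B|^{-1}\int_B|v|^m\dd)^{1/m}$. The Hardy--Littlewood maximal
operator is denoted by $\mathcal M$. The radius below is chosen by a stopping
rule of Calder\'on--Zygmund type.

\begin{lemma}[Adapted discs]\label{lem:discs}
Let $p\ge16$, $q=2p/(p+2)$, and $f_*=(\mathcal Mf^q)^{1/q}$. For every $x$
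there are $0<\ell\le1/16$ and $\sigma>0$ with the following properties. Put
$B=B(x,\ell)$ and $A=\sigma^2\ell^{-2}+R^2\sigma^{4-2\alpha}$. Then
\begin{gather}
 c\le\sigma^2\le H,\qquad\sigma\le C\ell\|f\|_{L^2},\qquad
 \sigma\le C\ell^2\inf_Bf_*,\label{eq:disc1}\\
 \inf_{2B}s\ge c\sigma,\qquad\av s_{2B,m}\le C_m\sigma\quad(1\le m<\infty),
 \label{eq:disc2}\\
 \av Q_{2B,1}\le C\sigma^2\ell^{-2},\qquad
 \av Q_{B(x,a),1}\le C\|f\|_{L^2}^2\quad(\ell\le a\le2),\label{eq:disc3}\\
 \av{\Gamma+g^2}_{B,p/2}\le C\av{g^2}_{2B,1}+C\sigma^{-2\alpha}A.\label{eq:disc4}
\end{gather}
The constants may depend on $p$, but not on $x$.
\end{lemma}
\begin{proof}
Write $B_a=B(x,a)$. A small $\delta>0$ and a large $K$ will be fixed in terms
of $p$.

\emph{The radius.} Since $f\ge s$, we have
$\av f_{B_{4a},q}\ge\frac1{16}\av s_{B_a,1}$. By continuity, there is
$0<r\le4\sqrt\delta$ such that
\begin{equation}\label{eq:stop}
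 r^2\av f_{B_{4r},q}=\delta\sigma,\qquad\sigma:=\av s_{B_r,1}.
\end{equation}
Set $\ell=r/(2K)$. The average in \eqref{eq:stop} is at most
$Cr^{-1}\|f\|_{L^2}$, and at most $Cf_*(y)$ for every $y\in B_r$. This proves
\eqref{eq:disc1}.

Since $q>1$, the weak Harnack inequality \cite[Theorem~8.18]{GT} applies to the
second inequality in \eqref{eq:heat}. In the plane it states that
\[
 \av s_{B_{2a},m}\le C_{m,q}\Bigl(\inf_{B_a}s+a^2\av f_{B_{4a},q}\Bigr),
 \qquad a>0,\quad1\le m<\infty .
\]
Take $a=r$ and $\delta$ small. We obtain $s\ge c\sigma$ on $B_r$ and
$\av s_{B_{2r},m}\le C_m\sigma$, with constants independent of $\delta$ and
$K$. This implies \eqref{eq:disc2}. For $r\le a\le2$, we obtain
\[
 \av s_{B_{2a},2}\le C(\sigma+a\|f\|_{L^2})\le Ca\|f\|_{L^2}.
\]
Testing the first inequality in \eqref{eq:heat} by a cutoff function gives
\[
 \int_{B_a}Q\dd\le C\av s_{B_{2a},2}^2+C\int_{B_{2a}}sf\dd .
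\]
For $a=r$, the right-hand side is at most $C\sigma^2$, by H\"older's inequality
and \eqref{eq:stop}. For $r\le a\le2$, it is at most $Ca^2\|f\|_{L^2}^2$. With
\eqref{eq:disc1}, these two bounds prove \eqref{eq:disc3}.

\emph{Smallness of $\nabla\log\mu$.} We use Moser's logarithmic
test~\cite{Moser}. Let $\chi$ equal one on $2B=B_{r/K}$, vanish outside $B_r$,
and satisfy $\|\nabla\chi\|_{L^2}^2=2\pi/\log K$. Testing \eqref{eq:heat} by
$\chi^2/\theta$ gives
\[
 \kappa\int\chi^2|\nabla\log\theta|^2\dd
 \le2\kappa\int\chi\nabla\chi\cdot\nabla\log\theta\dd+\int\chi^2\frac fs\dd .
\]
Since $|\nabla\log\mu|\le|\nabla\log\theta|$ and $s\ge c\sigma$ on $B_r$, we
conclude from \eqref{eq:stop} that
\begin{equation}\label{eq:small}
 \|\nabla\log\mu\|_{L^2(2B)}^2\le C\Bigl(\frac1{\log K}+\delta\Bigr),
\end{equation}
with $C$ independent of $\delta$ and $K$.

\emph{The local flux estimate.} All averages in this step are over $2B$. By
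Korn's inequality, we can subtract a rigid motion from $u$ so that the
difference $v$ satisfies
\[
 \av{\nabla v}_2+\ell^{-1}\av v_p\le C\av\bD_2 .
\]
This changes neither $\bD$ nor $\nabla\omega$. Let $\phi\in C_c^\infty(2B)$
equal one on $B$, with $0\le\phi\le1$ and $|\nabla\phi|\le C/\ell$. Put
$X=\av{\phi g}_p+\av{\phi\nabla v}_p$. In complex notation, the left-hand side
of \eqref{eq:fluxg} is $(\partial_1+i\partial_2)(g+i\curl v)$. The Cauchy
transform maps $L^q$ to $L^p$, because $1/q=1/2+1/p$. Hence
\[
 \av{\phi g}_p+\av{\phi\curl v}_p
 \le C\Bigl(\|\nabla\log\mu\|_{L^2(2B)}X
   +\ell\av{\rho\dot u/\mu}_q+\av g_2+\av\bD_2\Bigr).
\]
Also $|d|\le|g|/2+P/\nu$. The div--curl estimate for $\phi v$ therefore gives
\[
 \av{\phi\nabla v}_p
 \le C\bigl(\av{\phi g}_p+\av{\phi\curl v}_p+\av{P/\nu}_p+\av\bD_2\bigr).
\]
The constants in these two inequalities depend only on $p$. Fix $\delta$ and
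$K$ so that, by \eqref{eq:small}, the term containing $X$ can be absorbed. Then
\[
 X\le C\bigl(\av g_2+\av\bD_2+\ell\av{\rho\dot u/\mu}_q+\av{P/\nu}_p\bigr).
\]
We have $\mu\ge c\sigma^{2\alpha}$ on $2B$. Thus \eqref{eq:disc3} and
\eqref{eq:stop} bound the second and third terms by
$C\sigma^{1-\alpha}/\ell$. Finally,
\[
 \Gamma\le2|\bD|^2+g^2+\frac{2\Pi}\mu,\qquad
 \Bigl(\frac P\nu\Bigr)^2\le\frac\Pi\mu\le CR^2\theta^{2-2\alpha}.
\]
Using \eqref{eq:disc2}, we obtain \eqref{eq:disc4}.
\end{proof}

The term $\av{g^2}_{2B,1}$ can be estimated in two ways. One loses the factor
$k$, and the other loses a power of the temperature.

\begin{lemma}[Two elliptic bounds]\label{lem:elliptic}
For every fixed $1\le m<\infty$,
\begin{equation}\label{eq:elliptic}
 \int\frac{Q^2}\theta\dd\lesssim kW,\qquad
 \|\Gamma\|_{L^m}+\|G^2\|_{L^m}\lesssim H^\alpha W .
\end{equation}
\end{lemma}
\begin{proof}
Fix $p\ge16$. By Besicovitch's theorem, a subfamily of the discs $B$ in
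Lemma~\ref{lem:discs} covers $\TT$ with bounded overlap. Equations
\eqref{eq:f} and \eqref{eq:disc1} give
\[
 A\le CW\le CM^4,\qquad\ell^{-1}\le CM^2,\qquad\sigma^2\ell^{-2}\ge c .
\]
Here $C$ may depend on $p$, while $C_*$ below does not.

For the first bound, $\nu/\mu\le Ck$ and \eqref{eq:Pd} give
$g^2\le Ck(Q+\Pi)/\mu$. Since $\Pi\le CR^2\theta^{2-\alpha}$, we have
$\av{g^2}_{2B,1}\le Ck\sigma^{-2\alpha}A$. By \eqref{eq:disc4} and
\eqref{eq:disc2},
\[
 \av Q_{B,p/4}\le\av\mu_{B,p/2}\av\Gamma_{B,p/2}\le CkA .
\]
Interpolation, with $\tau=4/(p-4)$, gives
\[
 \av Q_{B,2}^2\le\av Q_{B,1}^{1-\tau}\av Q_{B,p/4}^{1+\tau}
 \le CM^{C_*/p}\bigl(1+\av Q_{B,1}\bigr)kA .
\]
Divide by $\sigma^2$ and use \eqref{eq:disc1}--\eqref{eq:disc3}:
\[
\begin{aligned}
 \int_B\frac{Q^2}\theta\dd
 &\le CM^{C_*/p}k\Bigl(|B|\frac{\sigma^2}{\ell^4}
       +R^2\sigma^{2-2\alpha}\int_B(1+Q)\dd\Bigr)\\
 &\le CM^{C_*/p}k\int_B\bigl(f_*^2+R^2H^{1-\alpha}(1+Q)\bigr)\dd .
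\end{aligned}
\]
Since $q<2$, the maximal theorem gives $\|f_*\|_{L^2}\le C\|f\|_{L^2}$. Sum
over the discs and take $p$ large to obtain the first bound.

For the second bound, $\bT=GI+2\mu(\bD-dI)$ gives
\begin{equation}\label{eq:representation}
 G=\bar G+\Delta^{-1}\diver(\rho\dot u)-\Delta^{-1}\diver\diver F,
 \qquad F=2\mu(\bD-dI).
\end{equation}
The density moment in \eqref{eq:basic} controls the mean:
\[
 |\bar G|^2\le C\int\nu\dd\int Q\dd+C\le CH^{1+\alpha}\le CH^\alpha W .
\]
The second term in \eqref{eq:representation} has $L^p$ norm at most
$C\|\rho\dot u\|_{L^2}\le C\sqrt W$. Its quadratic mean over $2B$ is thus at
most $C\ell^{-2/p}\sqrt W$.

For the third term, $|F|^2\le CH^\alpha Q$, so \eqref{eq:disc3} gives
$\av F_{B(x,a),2}^2\le CH^\alpha W$ for $\ell\le a\le2$. The operator
$\Delta^{-1}\diver\diver$ is bounded on $L^2(\TT)$, and its kernel is at most
$C|z|^{-2}$ away from the origin. Use the first fact for $F\mathbf1_{4B}$, and
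the second on each of the $O(\log M)$ dyadic annuli outside $4B$. The quadratic
mean of the third term over $2B$ is then at most $C(H^\alpha W)^{1/2}\log M$.
Consequently,
\[
 \av{g^2}_{2B,1}\le C\sigma^{-4\alpha}\av{G^2}_{2B,1}
 \le CM^{C_*/p}\sigma^{-4\alpha}H^\alpha W .
\]
Since $\sigma^{2\alpha}\le H^\alpha$, the same bound holds for
$\sigma^{-2\alpha}A$. Now \eqref{eq:disc4}, $\sigma\ge c$, and
$\av{\mu^2}_{B,p/2}\le C\sigma^{4\alpha}$ yield
\[
 \av{\Gamma+G^2}_{B,p/4}\le CM^{C_*/p}H^\alpha W .
\]
Raise this to the power $p/4$, multiply by $|B|$, sum over the discs, and take
$p\ge4m$ large.
\end{proof}

The errors in the next subsection are measured by
\begin{equation}\label{eq:error}
 \cE=\int\fe\dd,\qquad
 \fe=\nu(\Gamma^2+|L|^4)+\frac{|L|^2|\nabla\theta|^2}\theta
      +\Pi w^2+\frac{P^4}{\mu^3}.
\end{equation}

\begin{lemma}[Temperature and error bounds]\label{lem:error}
We have
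\begin{equation}\label{eq:errorbound}
 H\lesssim h,\qquad\|\Delta\theta\|_{L^2}^2\lesssim khW,\qquad
 \cE\lesssim k^{5/3}h^{1-\alpha}W .
\end{equation}
\end{lemma}
\begin{proof}
The temperature equation gives $\kappa|\Delta\theta|\le\frac32Q+sf$. By
\eqref{eq:f} and \eqref{eq:elliptic},
$\|\Delta\theta\|_{L^2}^2\lesssim kHW$. Thus $\|\theta\|_{H^2}$ is bounded by a
fixed power of $M$. For $\tau=2/(p+2)$, the Gagliardo--Nirenberg inequality
\[
 \|\theta\|_{L^\infty}\le C_p\|\theta\|_{L^p}^{1-\tau}\|\theta\|_{H^2}^\tau
\]
and \eqref{eq:thetap} give $\|\theta\|_{L^\infty}\lesssim h$ on taking $p$
large. This proves the first two assertions.

Since $\alpha<1/2$, we have $\Gamma^2\le CH^{1-2\alpha}Q^2/\theta$. We may also
interpolate between $\|\Gamma\|_{L^1}\le Ch$ and $\|\Gamma\|_{L^m}$ with $m$
large. Lemma~\ref{lem:elliptic} therefore gives the two bounds
\begin{equation}\label{eq:twobounds}
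 \|\Gamma\|_{L^2}^2\lesssim kh^{1-2\alpha}W,\qquad
 \|\Gamma\|_{L^2}^2\lesssim h^{1+\alpha}W .
\end{equation}
Their geometric mean with weights $2/3$ and $1/3$ is $k^{2/3}h^{1-\alpha}W$.
Korn's inequality gives $\|L\|_{L^4}^4\le C\|\Gamma\|_{L^2}^2$, so
\[
 \int\nu(\Gamma^2+|L|^4)\dd\le C(k+H^\alpha)\|\Gamma\|_{L^2}^2
 \lesssim k^{5/3}h^{1-\alpha}W .
\]
Next, the identity
\[
 \int\frac{|\nabla\theta|^4}{\theta^2}\dd
 =\int\frac1\theta\diver(|\nabla\theta|^2\nabla\theta)\dd
\]
and Cauchy--Schwarz bound the left-hand side by $C\|\Delta\theta\|_{L^2}^2$.
Hence
\[
 \int\frac{|L|^2|\nabla\theta|^2}\theta\dd
 \le C\|\Gamma\|_{L^2}\|\Delta\theta\|_{L^2}\lesssim kh^{1-\alpha}W .
\]
Finally,
\[
 \int\Bigl(\Pi w^2+\frac{P^4}{\mu^3}\Bigr)\dd
 \le CRH^{1-\alpha}Y+CR^3H^{3-3\alpha}\le CRH^{1-\alpha}W .\qedhere
\]
\end{proof}

\subsection{The acceleration and the heating rate}

Following Hoff~\cite{Hoff}, we apply $\partial_t+\diver(u\,\cdot)$ to the
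momentum and temperature equations. The second is then tested by $w$. This
produces the cancellation that underlies the decay of the Fisher information
along the heat flow. Define
\begin{gather*}
 \fd=\mu\bigl(|\dot\bD|^2+w^2|\bD|^2\bigr)+\lambda\bigl(\dot d^2+w^2d^2\bigr),\\
 \cD=\int\bigl(\fd+\theta|\nabla w|^2\bigr)\dd,\qquad
 \cC=\frac18\int\omega^2\tr\bT\dd .
\end{gather*}
Note that $\nu(\dot d^2+w^2d^2)+Qw^2\le C\fd$.

\begin{lemma}[Joint energy inequality]\label{lem:joint}
We have
\begin{equation}\label{eq:joint}
 (Y+\cC)'+c\cD\le C\cE .
\end{equation}
Moreover,
\begin{equation}\label{eq:relations}
 \cC^2\le Ch\cE,\qquad Y^2\le Ch(\cD+\cE),\qquad|h'|^2\lesssim h(\cD+\cE).
\end{equation}
\end{lemma}
\begin{proof}
Put $b=\theta\mu'/\mu$, so that $|b|\le\alpha_1$. Since $\dot\mu=b\mu w$,
$\dot\lambda=-\rho\lambda'd$, and $\dot P=P(w-d)$,
\[
 \dot\bT=\bU+\zeta I,\qquad
 \bU=2\mu\dot\bD+2b\mu w\bD+\lambda\dot dI,\qquad
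 \zeta=-\rho\lambda'd^2-P(w-d).
\]
We have $|\bS|^2\le C\nu Q$ and
$P^2|L|^2/\mu\le P^4/\mu^3+\mu|L|^4$. The definitions therefore give
\begin{equation}\label{eq:pointwise}
\begin{gathered}
 |\bU|^2\le C\nu\fd,\qquad\zeta^2+P^2w^2\le C\nu\fe,\qquad Q|L|^2\le C\fe,\\
 |\bT|^2\le C\nu(Q+\Pi),\qquad|\bT|^2|L|^2\le C\mu\fe .
\end{gathered}
\end{equation}
We write $\mathcal R$ for any quantity bounded by $C\sqrt{\cE(\cD+\cE)}$. For
a scalar $\phi$ and a vector field $F$, we use
\[
 \partial_t(\rho\phi)+\diver(u\rho\phi)=\rho\dot\phi,\qquad
 \partial_t\diver F+\diver(u\diver F)=\diver(\dot F+dF-LF).
\]

\emph{The momentum equation.} Apply these identities to each row of
$\rho\dot u=\diver\bT$ and test by $\dot u$. Since $\nabla\dot u=\dot L+L^2$,
\[
 \frac12\ddt\int\rho|\dot u|^2\dd
 +\int\bigl(\dot\bT+\bT(dI-L^{\mathsf T})\bigr):(\dot L+L^2)\dd=0 .
\]
Write $L=\bD+\frac12\omega J$, where $J$ is the rotation by $\pi/2$. The
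matrices $\dot\bT$ and $\bT(dI-\bD)$ are symmetric, and $(\bT J):J=\tr\bT$.
The only term containing $\dot\omega$ is therefore
\[
 \frac14\int\omega\dot\omega\tr\bT\dd
 =\cC'-\frac18\int\omega^2(\tr\dot\bT+d\tr\bT)\dd .
\]
Apart from $\cC'$ and $\int\bU:\dot\bD\dd$, all terms have integrands bounded
by
\[
 C\bigl(|\zeta\dot d|+|\dot\bT||L|^2+|\bT||L||\dot\bD|+|\bT||L|^3\bigr).
\]
By \eqref{eq:pointwise}, this is at most $C\sqrt{\fe(\fd+\fe)}$. Hence
\begin{equation}\label{eq:momentum2}
 \ddt\Bigl(\frac12\int\rho|\dot u|^2\dd+\cC\Bigr)+\int\bU:\dot\bD\dd=\mathcal R .
\end{equation}

\emph{The temperature equation.} In the same way,
\[
 c_v\rho\ddot\theta
 =\kappa\diver\bigl(\nabla\dot\theta+(dI-2\bD)\nabla\theta\bigr)+\dot N+dN .
\]
Multiply by $w$. Since $\dot\theta=\theta w$, the temperature equation gives
\[
 c_v\rho w\ddot\theta
 =\frac{c_v}2\rho D_t(\theta w^2)+\frac12w^2(\kappa\Delta\theta+N).
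\]
On integration, $\frac\kappa2w^2\Delta\theta$ gives
$-\kappa\int w\nabla\theta\cdot\nabla w\dd$. The same term arises on the right
from $\nabla\dot\theta=\theta\nabla w+w\nabla\theta$, and the two cancel. Thus
\[
\begin{aligned}
 \frac{c_v}2\ddt\int\rho\theta w^2\dd
 &+\int\Bigl(\kappa\theta|\nabla w|^2+\frac12Nw^2-\dot Nw\Bigr)\dd\\
 &=\int\bigl(\kappa(2\bD-dI)\nabla\theta\cdot\nabla w+dNw\bigr)\dd
 =\mathcal R .
\end{aligned}
\]
Here $N=Q-Pd$ and $\dot N=\bU:\bD+\bS:\dot\bD+\zeta d-P\dot d$. By
\eqref{eq:pointwise},
\[
 P|d|w^2+|\zeta dw|+P|\dot dw|\le C\sqrt{\fe\fd}.
\]
We obtain
\begin{equation}\label{eq:heat2}
 \frac{c_v}2\ddt\int\rho\theta w^2\dd
 +\int\Bigl(\kappa\theta|\nabla w|^2+\frac12Qw^2
      -w(\bU:\bD+\bS:\dot\bD)\Bigr)\dd=\mathcal R .
\end{equation}

\emph{Coercivity.} Add one quarter of \eqref{eq:heat2} to \eqref{eq:momentum2}.
The viscous terms combine to
\begin{equation}\label{eq:form}
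\begin{aligned}
 &\bU:\dot\bD+\frac18Qw^2-\frac14w(\bU:\bD+\bS:\dot\bD)\\
 &\quad=2\mu\Bigl|\dot\bD-\frac{1-2b}4w\bD\Bigr|^2
   +\frac{1-4b^2}8\mu w^2|\bD|^2
   +\lambda\Bigl(\dot d-\frac14wd\Bigr)^2+\frac\lambda{16}w^2d^2 .
\end{aligned}
\end{equation}
This is at least $c\fd$, because $|b|\le\alpha_1<1/2$. Young's inequality
proves \eqref{eq:joint}.

\emph{The remaining relations.} By \eqref{eq:pointwise} and \eqref{eq:thetap},
$\int|\bT||L|^2\dd\le C\sqrt{h\cE}$. This bounds $\cC$. The undifferentiated
equations give
\[
 \int\rho|\dot u|^2\dd=-\int\bT:(\dot\bD+L^2)\dd,\qquad
 c_v\int\rho\theta w^2\dd=\int(Nw-\kappa\nabla\theta\cdot\nabla w)\dd .
\]
Since $|\bT:\dot\bD|+|Nw|\le C\sqrt{(Q+\Pi)\fd}$, the bound for $Y$ follows.

For $h'$, first note that
\[
 |\dot Q+dQ|=|\bU:\bD+\bS:\dot\bD-\rho\lambda'd^3+dQ|\le C\sqrt{Q(\fd+\fe)}.
\]
Next,
\[
 \ddt\int\frac{|\nabla\theta|^2}\theta\dd
 =\int\Bigl(2\nabla\theta\cdot\nabla w+w\frac{|\nabla\theta|^2}\theta
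   +\frac{(dI-2\bD)\nabla\theta\cdot\nabla\theta}\theta\Bigr)\dd .
\]
The first and third terms contribute at most $C\sqrt{h(\cD+\cE)}$. For the
second, test the temperature equation by $w\log\theta$:
\[
 \kappa\int w\frac{|\nabla\theta|^2}\theta\dd
 =\int\log\theta\,\bigl(Nw-c_v\rho\theta w^2
       -\kappa\nabla\theta\cdot\nabla w\bigr)\dd .
\]
By the estimates just proved, this is at most $C\sqrt{h(\cD+\cE)}\log M$ in
absolute value.
\end{proof}

\subsection{A weighted effective-flux estimate}

The next lemma replaces the logarithmic energy estimate
\cite[Lemma~2.5]{FJLL}. Put $\gamma=2/(2-\alpha)\in(1,4/3)$.

\begin{lemma}[Weighted energy]\label{lem:weighted}
There is an exponent $C_1$, depending only on $\alpha$ and $\beta$, such that
\begin{equation}\label{eq:polynomial}
 M+\int_0^S\cD\dt\le CR^{C_1}.
\end{equation}
Moreover,
\begin{equation}\label{eq:weighted}
 \int_0^S\frac{W^\gamma}h\dt\lesssim\bigl(R^2k^{5/3}\bigr)^\gamma .
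\end{equation}
\end{lemma}
\begin{proof}
Fix $0<\varepsilon<1$. By \eqref{eq:inth}, \eqref{eq:errorbound}, and
\eqref{eq:relations}, we may choose $\Lambda=C_\varepsilon M^\varepsilon\ge1$
so that, with $\mathcal B=\Lambda Rk^{5/3}$,
\begin{gather*}
 \int_0^Sh\dt\le\Lambda,\qquad H\le\Lambda h,\qquad
 |h'|\le\Lambda\sqrt{h(\cD+\cE)},\\
 W\le\Lambda R(Y+\mathcal Bh^{2-\alpha}),\qquad
 \cE\le\mathcal Bh^{1-\alpha}(Y+\mathcal Bh^{2-\alpha}).
\end{gather*}
The last bound and $\cC^2\le Ch\cE$ give
$|\cC|\le\frac12Y+C_2\mathcal Bh^{2-\alpha}$ for a constant $C_2$. Hence
\[
 Z:=Y+\cC+(C_2+1)\mathcal Bh^{2-\alpha}\asymp Y+\mathcal Bh^{2-\alpha},\qquad
 \cE+\mathcal B^2h^{3-2\alpha}\le C\mathcal Bh^{1-\alpha}Z .
\]
For any $\delta>0$, we have
\[
 |(\mathcal Bh^{2-\alpha})'|
 \le\delta(\cD+\cE)+\delta^{-1}\Lambda^2\mathcal B^2h^{3-2\alpha},\qquad
 \frac{Z^2}h\le C(\cD+\cE+\mathcal B^2h^{3-2\alpha}),
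\]
where the second inequality follows from \eqref{eq:relations}. Combining these
with \eqref{eq:joint} gives
\begin{equation}\label{eq:riccati}
 Z'+c\Bigl(\cD+\frac{Z^2}h\Bigr)\le C\Lambda^2\mathcal Bh^{1-\alpha}Z .
\end{equation}
Multiply by $Z^{\gamma-2}$. Since $1-1/\gamma=\alpha/2$,
\[
 h^{1-\alpha}Z^{\gamma-1}=\Bigl(\frac{Z^\gamma}h\Bigr)^{1-1/\gamma}h^{1/\gamma}.
\]
Young's inequality therefore yields
\[
 (Z^{\gamma-1})'+c\frac{Z^\gamma}h\le C(\Lambda^2\mathcal B)^\gamma h .
\]
As $Z(0)\le C\mathcal B$ and $3\gamma+1\le5$, integration gives
\begin{equation}\label{eq:Z}
 \sup_{t\le S}Z^{\gamma-1}+\int_0^S\frac{Z^\gamma}h\dt
 \le C\Lambda^5\bigl(Rk^{5/3}\bigr)^\gamma .
\end{equation}
We have $W\le C\Lambda RZ$, and $\varepsilon$ is arbitrary. This proves
\eqref{eq:weighted}.

Also $M\le R+C\Lambda\sup Z$. Choose $\varepsilon$ with
$\varepsilon(1+5/(\gamma-1))\le1/2$. Then \eqref{eq:Z} gives
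\[
 M\le CM^{1/2}\bigl(Rk^{5/3}\bigr)^{\gamma/(\gamma-1)},
\]
so $M$ is bounded by a fixed power of $R$. Integrating \eqref{eq:riccati} gives
such a bound for $\int_0^S\cD\dt$ as well.
\end{proof}

The exponent $C_1$ is large. As in the proof of \cite[Proposition~2.9]{FJLL},
we let it enter the flux estimate only through a small interpolation exponent.

\begin{proposition}[Flux bound]\label{prop:flux}
For every $\varepsilon>0$,
\begin{equation}\label{eq:fluxbound}
 \int_0^S\|G\|_{L^\infty}\dt\le C_\varepsilon R^{1+5\beta/6+\varepsilon}.
\end{equation}
\end{proposition}
\begin{proof}
Fix $2\le p<\infty$. By \eqref{eq:elliptic} and \eqref{eq:errorbound},
$\|G\|_{L^p}\lesssim h^{\alpha/2}W^{1/2}$. Since
$\frac\alpha2+\frac1{2\gamma}=1-\frac1{2\gamma}$, H\"older's inequality,
\eqref{eq:weighted}, and \eqref{eq:inth} give
\begin{equation}\label{eq:fluxp}
 \int_0^S\|G\|_{L^p}\dt
 \lesssim\Bigl(\int_0^S\frac{W^\gamma}h\dt\Bigr)^{\frac1{2\gamma}}
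         \Bigl(\int_0^Sh\dt\Bigr)^{1-\frac1{2\gamma}}
 \lesssim Rk^{5/6}.
\end{equation}

For the gradient, rewrite \eqref{eq:flux} as
\[
 \nabla G+\nabla^\perp(\mu\omega)
 =\rho\dot u-2(\bD-dI)\nabla\mu+\omega\nabla^\perp\mu .
\]
The Calder\'on--Zygmund estimate and $|\mu'|\le C$ give
\[
 \|\nabla G\|_{L^4}+\|\nabla(\mu\omega)\|_{L^4}
 \le CR\|\dot u\|_{L^4}+C\|L\|_{L^8}\|\nabla\theta\|_{L^8}.
\]
By Korn's inequality and \eqref{eq:poincare},
\[
 \|L\|_{L^8}^2\le C\|\Gamma\|_{L^4},\qquad
 \|\dot u\|_{L^4}\le C\bigl(\|\dot\bD\|_{L^2}+\|L\|_{L^4}^2+\sqrt Y\bigr).
\]
Also $\|\nabla\theta\|_{L^8}\le C\|\Delta\theta\|_{L^2}$. Hence
\eqref{eq:elliptic}, \eqref{eq:errorbound}, and \eqref{eq:polynomial} give
\begin{equation}\label{eq:fluxgradient}
 \int_0^S\bigl(\|G\|_{W^{1,4}}^2+\|\mu\omega\|_{W^{1,4}}^2\bigr)\dt\le CR^{C_3},
\end{equation}
where $C_3$ depends only on $\alpha$ and $\beta$.

With $\tau=4/(p+4)$, we have
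$\|G\|_{L^\infty}\le C_p\|G\|_{L^p}^{1-\tau}\|G\|_{W^{1,4}}^\tau$. H\"older's
inequality in time, \eqref{eq:fluxp}, and \eqref{eq:fluxgradient} now give
\[
 \int_0^S\|G\|_{L^\infty}\dt\lesssim R^{1+C_3\tau/2}k^{5/6}.
\]
Take $p$ large, and use $M\le CR^{C_1}$ for the factor hidden in $\lesssim$.
\end{proof}

\subsection{The density bound}\label{sec:density}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
Let $\Phi(\rho)=\int_1^\rho\lambda(z)z^{-1}\,\mathrm dz$. By \eqref{eq:lambda},
$\Phi(\rho)\ge c\rho^\beta-C$ for $\rho\ge1$. The continuity equation gives
\[
 D_t\Phi(\rho)=-\lambda d=-\frac\lambda\nu(G+P)\le|G| .
\]
Integrate along trajectories and apply Proposition~\ref{prop:flux}:
\[
 R^\beta\le C_\varepsilon R^{1+5\beta/6+\varepsilon}.
\]
Since $\beta>6$, a small $\varepsilon$ gives $R\le C$.

Now \eqref{eq:polynomial} gives $M+\int_0^S\cD\dt\le C$.
Lemmas~\ref{lem:elliptic} and~\ref{lem:error} bound $\|L\|_{L^8}$ and
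$\|\theta\|_{H^2}$, and \eqref{eq:poincare} bounds $\|u\|_{L^4}$. The integrals
of $G$ and $\mu\omega$ are bounded by \eqref{eq:fluxgradient}. Finally, the
temperature equation and \eqref{eq:poincare} give
\[
 \|\Delta\theta\|_{L^4}\le C\bigl(1+\|w\|_{L^4}+\|L\|_{L^8}^2\bigr)
 \le C\bigl(1+\sqrt\cD\bigr).
\]
This completes the proof of \eqref{eq:main} and \eqref{eq:extra}.
\end{proof}

\section{Construction and uniqueness of global smooth solutions}\label{sec:global}

We use the classical local theory of symmetric hyperbolic--parabolic systems
\cite{VH,Kawashima}, whose proofs apply without change on the torus. Let
$n\ge6$ be an integer. Data in $H^n$ with $\rho_0,\theta_0>0$ generate a unique
solution with $\rho,\theta>0$ and
\[
 (\rho,u,\theta)\in C([0,T_0];H^n),\qquad(u,\theta)\in L^2(0,T_0;H^{n+1}).
\]
The time $T_0$ depends only on the coefficients, the $H^n$ norm of the data,
$\inf\rho_0$, and $\inf\theta_0$. In this section, constants may also depend on
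$n$ and on these quantities.

\begin{lemma}[Higher-order estimates]\label{lem:higher}
If such a solution exists on $[0,S]$ with $S\le T$, then
\[
 \sup_{t\le S}\bigl(\|\rho^{-1}\|_{L^\infty}+\|(\rho,u,\theta)\|_{H^n}\bigr)\le C,
\]
with $C$ independent of $S$.
\end{lemma}
\begin{proof}
Set $\varphi=e+\|G\|_{W^{1,4}}+\|\mu\omega\|_{W^{1,4}}$. By
Proposition~\ref{prop:apriori}, $\varphi$ is bounded in $L^2(0,S)$. Since
$d=(G+P)/\nu$, we have $\|d\|_{L^\infty}+\|\omega\|_{L^\infty}\le C\varphi$.
The equation $\dot\rho=-\rho d$ then gives $\rho\ge c$.

Differentiating $d=(G+P)/\nu$ and using the div--curl estimate gives
\[
 \|\nabla^2u\|_{L^4}\le C\varphi\bigl(1+\|\nabla\rho\|_{L^4}\bigr).
\]
We use the Beale--Kato--Majda inequality in the form \cite[Lemma~2.4]{HL}:
\[
 \|\nabla u\|_{L^\infty}
 \le C\bigl(\|d\|_{L^\infty}+\|\omega\|_{L^\infty}\bigr)
       \log\bigl(e+\|\nabla^2u\|_{L^4}\bigr)+C\|\nabla u\|_{L^2}+C .
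\]
The continuity equation gives
\[
 \ddt\|\nabla\rho\|_{L^4}
 \le C\|\nabla u\|_{L^\infty}\|\nabla\rho\|_{L^4}+C\|\nabla^2u\|_{L^4}.
\]
Thus $y=\log(e+\|\nabla\rho\|_{L^4})$ satisfies $y'\le C\varphi^2y$. Put
$U=(\rho,u,\theta)$ and $V=(u,\theta)$. Gronwall's inequality and
\eqref{eq:extra} give
\begin{equation}\label{eq:control}
 \sup_{t\le S}\|U\|_{W^{1,4}}+\int_0^S\|V\|_{W^{2,4}}^2\dt\le C .
\end{equation}
Moreover, $U$ stays in a fixed compact subset of $\{\rho>0,\ \theta>0\}$.

The equations for $V$ have the form
\[
 V_t-\partial_i\bigl(A_{ij}(U)\partial_jV\bigr)
 =b_1(U)\nabla U+b_2(U)(\nabla U,\nabla V),
\]
with smooth coefficients and a uniformly positive definite tensor $A$. Let
$\partial^j$ be a derivative of order at most $n$. The product, composition,
and commutator estimates of Moser and Kato--Ponce type \cite{KP} bound both
$\|[\partial^j,A(U)]\nabla V\|_{L^2}$ and the $H^{n-1}$ norm of the right-hand
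side by
\[
 C\bigl(1+\|\nabla V\|_{L^\infty}\bigr)\|U\|_{H^n}
 +C\|\nabla U\|_{L^4}\|V\|_{W^{n,4}}.
\]
The same estimates give
\[
 \ddt\|\rho\|_{H^n}
 \le C\bigl(\|\nabla u\|_{L^\infty}\|\rho\|_{H^n}
      +\|\nabla\rho\|_{L^4}\|u\|_{W^{n,4}}+\|u\|_{H^{n+1}}\bigr).
\]
Use $\|V\|_{W^{n,4}}^2\le C\|V\|_{H^n}\|V\|_{H^{n+1}}$ and \eqref{eq:control}.
The $H^n$ energy estimate becomes
\[
 \ddt\|U\|_{H^n}^2+c\|V\|_{H^{n+1}}^2
 \le C\bigl(1+\|\nabla V\|_{L^\infty}^2\bigr)\|U\|_{H^n}^2 .
\]
The coefficient is integrable by \eqref{eq:control}, and Gronwall's inequality
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $n\ge6$, and suppose that the maximal existence time $T^*$ of the $H^n$
solution is finite. Proposition~\ref{prop:apriori} and Lemma~\ref{lem:higher},
with $T=T^*$, bound its $H^n$ norm, $\rho^{-1}$, and $\theta^{-1}$ on
$[0,T^*)$. Local solutions started at times close to $T^*$ then have a common
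lifespan, which contradicts maximality.

The solution is therefore global for every $n\ge6$, and by uniqueness it does
not depend on $n$. The equations give smoothness in time. Estimate
\eqref{eq:main} is contained in Proposition~\ref{prop:apriori}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CC}
S.~Chapman and T.~G.~Cowling,
\emph{The Mathematical Theory of Non-Uniform Gases}, 3rd ed.,
Cambridge University Press, 1970.

\bibitem{FH}
J.~Fan and X.~Huang,
Global strong solutions and asymptotic behavior for arbitrarily large initial
data of the 2D compressible Navier--Stokes equations with transport entropy,
arXiv:2512.18976, 2025.

\bibitem{FHL}
J.~Fan, X.~Huang, and M.~Lei,
Global strong solvability of the two-dimensional compressible Navier--Stokes
equations for large initial data, arXiv:2611.29893, 2026.

\bibitem{FJLL}
X.~Fan, S.~Jiang, J.~Li, and B.~L\"u,
Global strong solutions and large-time behavior for the two-dimensional
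compressible flow with general bulk viscosity, arXiv:2611.20577, 2026.

\bibitem{FN}
E.~Feireisl and A.~Novotn\'y,
\emph{Singular Limits in Thermodynamics of Viscous Fluids}, Birkh\"auser, 2009.

\bibitem{GT}
D.~Gilbarg and N.~S.~Trudinger,
\emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{Hoff}
D.~Hoff,
Discontinuous solutions of the Navier--Stokes equations for multidimensional
flows of heat-conducting fluids,
\emph{Arch. Ration. Mech. Anal.} \textbf{139} (1997), 303--354.

\bibitem{HL}
X.~Huang and J.~Li,
Existence and blowup behavior of global strong solutions to the two-dimensional
barotropic compressible Navier--Stokes system with vacuum and large initial data,
\emph{J. Math. Pures Appl.} (9) \textbf{106} (2016), 123--154.

\bibitem{JWX}
Q.~Jiu, Y.~Wang, and Z.~Xin,
Global well-posedness of 2D compressible Navier--Stokes equations with large
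data and vacuum, \emph{J. Math. Fluid Mech.} \textbf{16} (2014), 483--521.

\bibitem{KP}
T.~Kato and G.~Ponce,
Commutator estimates and the Euler and Navier--Stokes equations,
\emph{Comm. Pure Appl. Math.} \textbf{41} (1988), 891--907.

\bibitem{Kawashima}
S.~Kawashima,
\emph{Systems of a Hyperbolic--Parabolic Composite Type, with Applications to
the Equations of Magnetohydrodynamics}, doctoral thesis, Kyoto University, 1983.

\bibitem{KS}
A.~V.~Kazhikhov and V.~V.~Shelukhin,
Unique global solution with respect to time of initial-boundary value problems
for one-dimensional equations of a viscous gas,
\emph{J. Appl. Math. Mech.} \textbf{41} (1977), 273--282.

\bibitem{LS1}
Q.~Lei and X.~Song,
Global existence and large-time behavior of strong solutions to the
two-dimensional full compressible Navier--Stokes equations with degenerate heat
conductivity and large initial data, arXiv:2611.33110, 2026.

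\bibitem{LS2}
Q.~Lei and X.~Song,
Global well-posedness and large-time behavior of strong solutions to the
two-dimensional full compressible Navier--Stokes equations with large initial
data and vacuum at infinity, arXiv:2611.37646, 2026.

\bibitem{LLY}
Q.~Li, Z.~Liang, and Z.~Ye,
Global large-data strong solutions to the 2D barotropic compressible
Navier--Stokes equations with linear bulk viscosity, arXiv:2611.29247, 2026.

\bibitem{LLS1}
Y.~Li, P.~Lu, and Z.~Shang,
Global strong solutions to the 1D full compressible Navier--Stokes equations
with temperature-dependent coefficients and vacuum, arXiv:2610.04894, 2026.

\bibitem{LLS2}
Y.~Li, P.~Lu, and Z.~Shang,
Global well-posedness and asymptotic behavior of large strong solutions to the
3D full compressible Navier--Stokes equations with temperature-dependent
coefficients, arXiv:2508.06933, 2025.

\bibitem{LYZZ}
H.~Liu, T.~Yang, H.~Zhao, and Q.~Zou,
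One-dimensional compressible Navier--Stokes equations with temperature dependent
transport coefficients and large data,
\emph{SIAM J. Math. Anal.} \textbf{46} (2014), 2185--2228.

\bibitem{Moser}
J.~Moser,
On Harnack's theorem for elliptic differential equations,
\emph{Comm. Pure Appl. Math.} \textbf{14} (1961), 577--591.

\bibitem{VK}
V.~A.~Vaigant and A.~V.~Kazhikhov,
On existence of global solutions to the two-dimensional Navier--Stokes equations
for a compressible viscous fluid,
\emph{Siberian Math. J.} \textbf{36} (1995), 1108--1141.

\bibitem{VH}
A.~I.~Vol'pert and S.~I.~Hudjaev,
On the Cauchy problem for composite systems of nonlinear differential equations,
\emph{Math. USSR-Sb.} \textbf{16} (1972), 517--544.

\bibitem{WW}
L.~Wan and T.~Wang,
Symmetric flows for compressible heat-conducting fluids with temperature
dependent viscosity coefficients, arXiv:1702.07896, 2017.

\bibitem{WZh}
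H.~Wang and R.~Zhang,
Initial and initial boundary value problems for the Navier--Stokes equations
with temperature-dependent transport coefficients and large data,
arXiv:2609.24435, 2026.

\bibitem{WZ}
T.~Wang and H.~Zhao,
One-dimensional compressible heat-conducting gas with temperature-dependent
viscosity, arXiv:1505.05252, 2015.

\end{thebibliography}
\end{document}
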